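\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{construction}[theo]{Construction}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\FF{\mathbb{F}}
\def\O{\mathcal{O}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\D{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\L{\mathcal{L}}
\def\cV{\mathcal{V}}
\def\We{\mathfrak{W}}
\def\FS{\mathrm{Lag_{vc}}}
\def\db#1{\mathbf{D}^b({#1})}
\def\coh{\operatorname{coh}}
\def\qgr{\operatorname{qgr}}
\def\Perf{\operatorname{Perf}}
\def\Fuk{\operatorname{Fuk}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}
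\def\Pic{\operatorname{Pic}}
\def\rk{\operatorname{rk}}
\def\id{\mathrm{id}}
\def\lto{\longrightarrow}

\title[Mirror symmetry for rational surfaces]
{Mirror symmetry for rational surfaces:\\
Existence and uniqueness of Landau-Ginzburg models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a smooth projective variety of dimension at least two is
homologically mirror to an elliptic Lefschetz fibration over $\C$ if and only
if it is a rational surface containing a smooth anticanonical curve. This
extends the theorem of Auroux, Katzarkov and Orlov from Del Pezzo surfaces to
any number of blowups, infinitely close or not. Once noncommutative
deformations are included, it accounts for every class $[B+i\omega]$ on the
mirror fibrations. We then prove that the mirror is unique: every elliptic
fibration whose derived category of vanishing cycles is that of such a
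surface comes, together with its class $[B+i\omega]$, from one explicit
construction. We also classify the mirrors of these surfaces whose fibers
have boundary.
\end{abstract}

\maketitle

\section{Introduction}

Homological mirror symmetry \cite{Ko} is expected to relate a variety $X$ with
effective anticanonical class to a Landau-Ginzburg model $W:M\to\C$. When $W$
is a symplectic Lefschetz fibration, its vanishing cycles form a directed
$A_\infty$-category $\FS(W)$, defined by Seidel \cite{Se1,SeBook}, and the
expected relation is an equivalence
\begin{equation}\label{eq:hms}
\db{\coh(X)}\cong\db{\FS(W)}.
\end{equation}
We call $W$ a {\it mirror} of $X$ if (\ref{eq:hms}) holds.

In this paper a Landau-Ginzburg model is a Lefschetz fibration with connected
fibers on a manifold $M$ of real dimension four. The canonical bundle of $M$
is trivialized, so that $\FS(W)$ is $\Z$-graded. There are two kinds of
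models. In an {\it elliptic} model the fiber is closed, hence a torus, and $M$
carries a complexified symplectic form $B+i\omega$. In an {\it exact} model
the fiber is a surface of any genus with non-empty boundary, the symplectic
form is exact, and we allow a twisting class in $H^2(M,\C^*)$.

Auroux, Katzarkov and Orlov \cite[Theorems 1.4--1.6]{AKO} found elliptic
mirrors $W_k:M_k\to\C$ for the Del Pezzo surfaces obtained by blowing up
$k\le 8$ points of $\PP^2$, and for their noncommutative deformations along
an elliptic curve. They also treated one pair of infinitely close points, and
the nine base points of a pencil of cubics. In the other direction, they
identified $\db{\FS(W_k)}$ for generic $[B+i\omega]$.

Harder and Thompson \cite[\S 5]{HT} proposed that every rational surface with
a smooth anticanonical curve should have an elliptic mirror. They classified
the candidate fibrations topologically and matched the Grothendieck groups.
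Hacking and Keating \cite{HK}, following \cite{Ke}, constructed exact mirrors
for surfaces with an anticanonical cycle of rational curves and a
distinguished complex structure; see \cite{Si} for orbifolds. Gugiatti and
Rota \cite{GR} compared two constructions of mirrors for Del Pezzo surfaces of
low degree.

Our aim is to decide exactly which varieties have an elliptic mirror, and to
find all the mirrors of these varieties. By a {\it smooth anticanonical pair}
$(X,E)$ we mean a smooth projective rational surface with a smooth
anticanonical curve, or one of its noncommutative deformations along $E$
(see \S\ref{ss:surfaces}). Such an $X$ is either an iterated blowup of a plane
at $k\ge 0$ points of $E$, or a quadric, where the quadrics include $\FF_2$.

\begin{construction}\label{constr}
Choose a {\it uniformization} of $E$, that is, an isomorphism
$\Pic^0(E)\cong\C/\Lambda_\tau$, where $\Lambda_\tau=\Z+\tau\Z$ and
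$\operatorname{Im}\tau>0$. Let $W_{X,E}:M\to\C$ be the genus one Lefschetz
fibration whose vanishing cycles in the fiber $\Sigma$ have the classes
\begin{equation}\label{eq:classes}
(1,0),\,(1,3),\,(1,6),\,\underbrace{(0,1),\dots,(0,1)}_{k}
\qquad\text{or}\qquad (1,0),\,(1,2),\,(1,2),\,(1,4),
\end{equation}
according to the type of $X$. Then $H_2(M)/\Z[\Sigma]$ is identified with the
group of classes in $K_0(X)$ whose restriction to $E$ has rank and degree
zero. We require that $[B+i\omega]\cdot[\Sigma]=\tau$, and that the value of
$[B+i\omega]$ on such a class be, modulo $\Lambda_\tau$, the determinant of
its restriction to $E$.
\end{construction}

\begin{theo}\label{th:exist}
For every smooth anticanonical pair $(X,E)$ and every uniformization,
$W_{X,E}$ is a mirror of $X$. Conversely, a fibration with vanishing cycles
$(\ref{eq:classes})$, with any $k\ge 0$ and any complexified symplectic form,
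is isomorphic to some $W_{X,E}$.
\end{theo}

This confirms the proposal of \cite{HT}. It includes all weak Del Pezzo
surfaces and all rational elliptic surfaces with a section, whatever their
configurations of $-2$-curves. The next result shows that no further variety
of dimension at least two can be added. By a {\it cycle} we mean a nodal
rational curve of arithmetic genus one, or a polygon of smooth rational
curves.

\begin{theo}\label{th:converse}
Let $X$ be a smooth connected projective variety of dimension at least two
which has a mirror $W$. Then $X$ is a rational surface. If $W$ is elliptic,
then $X$ contains a smooth anticanonical curve isomorphic to
$\C/\Lambda_\tau$, where $\tau=[B+i\omega]\cdot[\Sigma]$. If $W$ is exact,
then $X$ contains an anticanonical cycle.
\end{theo}

For example, the blowup of $\PP^2$ at ten points of a smooth cubic has a
mirror. The blowups at ten general points, and at ten smooth points of a
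cuspidal cubic, have none.

Our main result is that the derived category determines the mirror. For an
anticanonical cycle $D$, let $W_{X,D}$ be the exact mirror given by the
construction of \cite{HK}, with local systems on the vanishing cycles (see
\S\ref{ss:exact}).

\begin{theo}\label{th:unique}
Let $(X,E)$ be a smooth anticanonical pair, and let $W$ be any mirror of $X$.

$(i)$ If $X$ is noncommutative, then $W$ is elliptic and is isomorphic to
$W_{X,E}$ for some uniformization of $E$.

$(ii)$ If $X$ is commutative and $W$ is elliptic, then $W$ is isomorphic to
$W_{X,E'}$ for some smooth anticanonical curve $E'\subset X$ and some
uniformization of $E'$.

$(iii)$ If $X$ is commutative and $W$ is exact, then there is an
anticanonical cycle $D\subset X$ such that $W$ is obtained from $W_{X,D}$ by
attaching $1$-handles to the fiber, keeping the vanishing cycles and their
local systems.
\end{theo}

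An isomorphism of elliptic models is a fibered diffeomorphism which matches
the classes $[B+i\omega]$, see \S\ref{s:models}. The proof of Theorem
\ref{th:unique} also gives the following statement. It says that every full
exceptional collection consists of Lefschetz thimbles, for a suitable choice
of the equivalence (\ref{eq:hms}).

\begin{theo}\label{th:coll}
For a smooth anticanonical pair $(X,E)$, any two full exceptional collections
in $\db{\coh(X)}$ are related by mutations, shifts and an autoequivalence.
\end{theo}

For Del Pezzo surfaces \cite{KO} and for $\FF_2$ \cite{IOU} this is known,
and no autoequivalence is needed. The difficult range is $k\ge 10$, where the
Picard lattice has isometries fixing $K_X$ which lie outside the Weyl group.
On a general blowup at ten points, such an isometry produces Krah's phantom
\cite{Kr2}.

\begin{remark}
Theorem \ref{th:exist} is the easiest of these results. We restrict an
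exceptional collection to the anticanonical curve, as in \cite{ST,Ke,HK},
and apply mirror symmetry for elliptic curves \cite{PZ}. The other theorems
require us to recover the fiber and the vanishing cycles from an abstract
equivalence. For this we use the numerical results of Perling, Kuznetsov and
Krah \cite{Pe,Ku,Kr}, together with a deformation to a very general
noncommutative surface. Derived equivalences between two noncommutative
rational surfaces were studied by Rains \cite[\S 12]{Ra1}, under hypotheses
on the $-2$-curves.

Two questions are left open. We do not classify the exact mirrors of a
surface all of whose anticanonical curves are singular, and we do not treat
noncommutative deformations along singular curves.
\end{remark}

Section \ref{s:dbcoh} describes the derived categories of the surfaces and
proves Theorem \ref{th:coll}. Section \ref{s:models} deals with the topology
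of elliptic models, and \S\ref{s:lagvc} with categories of vanishing cycles.
The remaining theorems are proved in \S\ref{s:proofs}.

We work over $\C$. Categories, functors and equivalences are understood in the
DG or $A_\infty$ sense, and all functors are derived. For commutative $X$ this
does not restrict (\ref{eq:hms}), since $\db{\coh(X)}$ has a unique
enhancement \cite{LO}.

\section{Derived categories of coherent sheaves on rational surfaces}
\label{s:dbcoh}

\subsection{Directed categories}\label{ss:directed}

Let $\cC$ be a split-closed triangulated $A_\infty$-category with
finite-dimensional total cohomology in each morphism space. Assume that it is
Calabi-Yau of dimension one, in the sense that $\cC\cong\cC^\vee[-1]$ as
bimodules. An object $F$ is {\it spherical} if
$\Hom^*(F,F)=\C\oplus\C[-1]$. The twist $T_F(F')$ is the cone of the
evaluation map $\Hom^*(F,F')\otimes F\to F'$.

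Given spherical objects $F_0,\dots,F_r$, let $\A$ be the category with
objects $a_0,\dots,a_r$ in which the complex of morphisms from $a_i$ to $a_j$
is that from $F_i$ to $F_j$ if $i<j$, is $\C\cdot\id$ if $i=j$, and is zero if
$i>j$. We denote its derived category by $\D(F_\bullet)$. The $a_i$ form a
full exceptional collection in it, and the Krull-Schmidt theorem holds. The
inclusion of $\A$ into $\cC$ induces a functor
$$\rho:\D(F_\bullet)\lto\cC,\qquad \rho a_i=F_i.$$
It has a right adjoint $\rho_*$, which sends $F$ to the $\A$-module of
morphisms from the $F_i$ to $F$. We write $S$ for the Serre functor. The
following facts are standard, see \cite{SeBook,Se2}.

\begin{lemma}\label{l:dir}
$(a)$ The unit of adjunction fits into an exact triangle of functors
\begin{equation}\label{eq:s}
S[-2]\stackrel{s}{\lto}\id\lto\rho_*\rho .
\end{equation}

$(b)$ Let $\rho:\D\to\cC$ be any functor with a right adjoint and a triangle
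$(\ref{eq:s})$, and let $(b_i)$ be a full exceptional collection in $\D$. Then
the $\rho b_i$ are spherical, and there is an equivalence
$\D\cong\D(\rho b_\bullet)$ which takes $b_i$ to $a_i$ and commutes with the
functors to $\cC$.

$(c)$ The cone of the counit $\rho\rho_*F\to F$ is
$T_{F_0}\cdots T_{F_r}(F)$.
\end{lemma}

\begin{proof}
$(a)$ Let $\B$ be the $\A$-bimodule of all morphisms between the $F_i$. The
functors $\rho_*\rho$ and $S$ are given by $\B$ and $\A^\vee$. The composite
$\A\to\B\cong\B^\vee[-1]\to\A^\vee[-1]$ vanishes, because the Hochschild
homology of $\A$ lies in degree zero. So we get a map from the cone of
$\A\to\B$ to $\A^\vee[-1]$. It is a quasi-isomorphism on each pair
$(a_i,a_j)$: both sides vanish if $i<j$, and otherwise it is the Calabi-Yau
duality.

$(b)$ The space $\Hom^*(b_i,Sb_j)=\Hom^*(b_j,b_i)^\vee$ is zero for $i<j$ and
is $\C$ for $i=j$. Hence $\rho$ is bijective on $\Hom^*(b_i,b_j)$ for $i<j$,
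and $\rho b_i$ is spherical.

$(c)$ Let $b\in\langle a_0,\dots,a_{r-1}\rangle$ be the cone of
$\Hom^*(a_r,\rho_*F)\otimes a_r\to\rho_*F$. The counit induces a map
$\rho b\to T_{F_r}F$ with the same cone. By the five lemma, this map induces
isomorphisms $\Hom^*(a_i,b)\cong\Hom^*(F_i,T_{F_r}F)$ for $i<r$. It is
therefore the counit for the shorter collection, and we conclude by
induction.
\end{proof}

\subsection{Rational surfaces and their noncommutative deformations}
\label{ss:surfaces}

Let $E$ be a smooth curve of genus one and $\cC=\db{\coh(E)}$. The spherical
objects are the shifts of stable bundles and of skyscraper sheaves. Up to an
even shift, such an object is determined by its class in
$K_0(E)=\Z\oplus\Pic(E)$, and its rank and degree are coprime \cite{At}.

\begin{defi}
A {\it standard collection} on $E$ is a sequence of one of two types:
\begin{itemize}
\item $(\L_0,\L_1,\L_2,\O_{p_1},\dots,\O_{p_k})$, with line bundles of degrees
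$0,3,6$ and arbitrary points $p_j$, not necessarily distinct;
\item $(\L_0,\L_1,\L_1',\L_2)$, with line bundles of degrees $0,2,2,4$.
\end{itemize}
Its {\it parameter} $q\in\Pic^0(E)$ is $\L_0^{-1}\L_1^2\L_2^{-1}$ in the first
case and $\L_0^{-1}\L_1\L_1'\L_2^{-1}$ in the second.
\end{defi}

Suppose that $E$ is an anticanonical curve on a rational surface $X$. Every
$-1$-curve meets $E$ transversely at one point, and every smooth rational
curve has square at least $-2$. So the minimal models of $X$ are among $\PP^2$,
$\FF_0$ and $\FF_2$. The blowup of $\FF_0$ or $\FF_2$ at a point of $E$
dominates $\PP^2$. Hence $X$ is $\FF_0$, $\FF_2$, or an iterated blowup of
$\PP^2$ at points $p_1,\dots,p_k$ of the successive proper transforms of a
smooth cubic. By \cite{Or}, $X$ has a full exceptional collection
$$(\O,\O(h),\O(2h),\O_{e_1},\dots,\O_{e_k})\qquad\text{or}\qquad
(\O,\O(f),\O(f'),\O(f+f')).$$
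Here $h$ is the class of a line, $e_j$ is the total transform of the $j$-th
exceptional curve, $f$ is a fiber, and $f'^2=0$, $f\cdot f'=1$.

Restriction to $E$ satisfies (\ref{eq:s}), with $s$ an equation of $E$, and
takes this collection to a standard collection $F_\bullet$ with $q=0$. So
$\db{\coh(X)}\cong\D(F_\bullet)$ by Lemma \ref{l:dir}$(b)$. Every standard
collection with $q=0$ arises in this way, up to tensoring with $\L_0$. Indeed,
for the first type we embed $E$ into $\PP^2$ by $\L_1\L_0^{-1}$. For the
second we embed it into $\FF_0$ if $\L_1\not\cong\L_1'$, and into $\FF_2$
otherwise.

When $q\ne 0$, the category $\D(F_\bullet)$ is the derived category of a
noncommutative surface $X$. This surface is an iterated blowup, in the sense
of \cite{VdB}, of an elliptic plane \cite{ATV,BP}, or a noncommutative
deformation of $\FF_0$ or $\FF_2$; see \cite{Ra1} and \cite[\S 4]{Ra2}. As in
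\cite[\S 2.3]{AKO}, we take this description as the definition of
$\db{\coh(X)}$. For distinct $p_j$ one obtains the algebras $B_{K,\mu}$ of
\cite{AKO} on replacing $(a_0,a_1,a_2)$ by its dual collection. Thus a smooth
anticanonical pair is given by a standard collection, and we call it
{\it noncommutative} if $q\ne0$.

For $x\in E$, put $P_x=\rho_*\O_x$.

\begin{lemma}\label{l:points}
We have $\rho P_x\cong\O_x\oplus\O_{x+q}[1]$ and $SP_x[-2]\cong P_{x+q}$. In
particular
\begin{equation}\label{eq:PP}
\Hom^*(P_x,P_y)=\Hom^*(\O_x,\O_y)\oplus\Hom^{*-1}(\O_{x+q},\O_y),
\end{equation}
so the $P_x$ are pairwise non-isomorphic and $\End(P_x)=\C$.
\end{lemma}

\begin{proof}
The twist $T_{\O_p}$ is the tensor product with $\O(p)$, and so fixes $\O_x$.
The twists by the line bundles, applied from the last to the first, act by
\begin{gather*}
\O_x\mapsto\L_2(-x)[1]\mapsto\L_1^2\L_2^{-1}(x)[2]\mapsto\O_{x+q}[2],\\
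\O_x\mapsto\L_2(-x)[1]\mapsto\O_{x'}[1]\mapsto\L_1(-x')[2]\mapsto\O_{x+q}[2]
\end{gather*}
for the two types respectively, where $\O(x')=\L_2\L_1'^{-1}(-x)$. As $\Ext^2$
vanishes on $E$, Lemma \ref{l:dir}$(c)$ gives the first formula. It follows
that $\rho_*\rho P_x\cong P_x\oplus P_{x+q}[1]$. The unit is split injective
on the image of $\rho_*$, so (\ref{eq:s}) also gives
$\rho_*\rho P_x\cong P_x\oplus SP_x[-1]$. The second formula follows by
Krull-Schmidt.
\end{proof}

\subsection{Exceptional collections}\label{ss:coll}

Let $\D=\D(F_\bullet)$ for a standard collection. The Euler form of $K_0(\D)$
in the basis $[a_i]$ depends only on the type of the collection. So we may
identify $K_0(\D)$ with the Grothendieck group of a commutative surface of
that type, and speak of the rank and of $c_1$. If $K$ denotes the canonical
class, then $\rho v$ has rank $\rk v$ and degree $-K\cdot c_1(v)$. Since
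$\chi(v,P_x)=\rk v$, the class of $P_x$ is that of a point.

\begin{prop}\label{p:num}
Every full exceptional collection $(b_i)$ in $\D$ can be transformed by
mutations and shifts into one for which $[b_i]=[a_i]$ for all $i$.
\end{prop}

The main step is a positivity statement. Its proof uses very general
parameters, as do the arguments against phantoms in \cite{BK,Mu}.

\begin{lemma}\label{l:pos}
Suppose that $F_\bullet$ is of the first type. Let $b\in\D$ be an exceptional
object with $\rho b\cong\O_y$ for some $y\in E$, and write
$c_1(b)=dh-\sum m_je_j$. Then either $c_1(b)$ is one of the $e_j$, or
$m_j\ge0$ for all $j$.
\end{lemma}

\begin{proof}
{\it Step 1: we may assume that $\rho:K_0(\D)\to K_0(E)$ is injective.}
Let $R$ be the completed local ring of
$\Pic^0(E)\times\Pic^3(E)\times\Pic^6(E)\times E^k$ at the point $F_\bullet$.
The universal sheaves on $E_R$ span a directed category over $R$. By homotopy
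transfer, it has an $A_\infty$-model whose morphism complexes are free of
finite rank. Write $b$ as a twisted complex over the closed fiber. The
obstructions to lifting its differential order by order lie in sums of copies
of $\Ext^2(b,b)=0$, so $b$ lifts to a twisted complex $b_R$. The perfect
complex $\rho b_R$ on $E_R$ has closed fiber $\O_y$. Hence it is a flat family
of sheaves of length one.

Now extend scalars to an algebraic closure of the fraction field of $R$, which
is abstractly isomorphic to $\C$. The class of $b$ is unchanged, and $\rho b$
is still a skyscraper sheaf. The determinants of the $F_i$ have become
linearly independent over $\Z$, since any relation between them defines a
proper closed subset of the parameter space. This gives injectivity.

{\it Step 2: projection to the plane.}
Since $\rho[P_x]=-q$, injectivity shows that $q$ has infinite order, and that
the $p_j$ lie in distinct orbits of translation by $q$. If $y$ lies in the
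orbit of $p_j$, then $[b]-[a_{2+j}]$ is a multiple of $[P_x]$, and
$c_1(b)=e_j$. So assume that $y,p_1,\dots,p_k$ lie in distinct orbits.

The objects $a_3,\dots,a_{k+2}$ are mutually orthogonal. Hence there is an
exact triangle
$$\textstyle\bigoplus_j V_j\otimes a_{2+j}\lto b\lto b',\qquad
b'\in\D'=\langle a_0,a_1,a_2\rangle,$$
with graded vector spaces $V_j$. It gives
\begin{equation}\label{eq:bprime}
\textstyle\rho b'\cong\O_y\oplus\bigoplus_j V_j[1]\otimes\O_{p_j},\qquad
m_j=\chi(V_j[1]).
\end{equation}
It is enough to show that $\rho b'$ is concentrated in degree zero.

We recall the following from \cite{ATV,AV,BP}. There is a noetherian graded
algebra $A$, a three-dimensional Sklyanin algebra, with a central
non-zero-divisor $g$ of degree three such that $\qgr(A/g)\cong\coh(E)$. Here
$\qgr$ denotes finitely generated graded modules modulo finite-dimensional
ones. The objects $A,A(1),A(2)$ form a full strong exceptional collection in
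$\db{\qgr A}$, and the data can be chosen so that they restrict to
$\L_0,\L_1,\L_2$. This identifies $\D'$ with $\db{\qgr A}$, and $\rho$ with
reduction modulo $g$. For $H\in\qgr A$, the only cohomology sheaves of
$\rho H$ are the kernel $\cH^{-1}\rho H$ and the cokernel $\cH^0\rho H$ of
$g:H(-3)\to H$. If $H\ne0$ then its Hilbert polynomial is non-zero, so
$[H]\ne 0$.

{\it Step 3: the cohomology of $b'$.}
Let $H^n\in\qgr A$ be the cohomology objects of $b'$. There are exact
sequences
$$0\lto\cH^0\rho H^n\lto\cH^n\rho b'\lto\cH^{-1}\rho H^{n+1}\lto0 .$$
So each $\rho H^n$ is supported on $\{y,p_1,\dots,p_k\}$.

Let $H'\subset H^n$ be the largest subobject killed by a power of $g$. Since
$g$ is injective on $H^n/H'$, the cohomology of $\rho H'$ embeds into that of
$\rho H^n$. The kernels of the powers of $g$ filter $H'$, and the successive
quotients embed into twists of $\cH^{-1}\rho H^n$. Thus $H'$ is an iterated
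extension of skyscraper sheaves at points $x_1,\dots,x_l$ of $E$. By Lemma
\ref{l:points}, applied to $\D'$, the zero-cycle of $\rho H'$ is
$\sum_i\bigl((x_i)-(x_i+q)\bigr)$. If $l>0$, its support contains two
distinct points of one orbit, because $q$ has infinite order. This is
impossible, so $H'=0$.

Hence $\rho H^n=\cH^n\rho b'$. For $n\ne0$ this sheaf is supported on the
$p_j$, by (\ref{eq:bprime}). By injectivity, $[H^n]$ is then a combination of
$[a_3],\dots,[a_{k+2}]$. It is also a combination of $[a_0],[a_1],[a_2]$. So
$[H^n]=0$, and $H^n=0$ for all $n\neq 0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:num}]
We use the following results of Krah \cite[Theorem 1.2 and \S 2]{Kr} on the
Grothendieck group of a rational surface. Call two exceptional bases
{\it equivalent} if they are related by mutations and sign changes.
\begin{enumerate}
\item Any two exceptional bases become equivalent after applying to one of
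them an isometry which preserves the rank function.
\item If the group has rank at most $12$, any two exceptional bases are
equivalent.
\item An isometry which preserves the rank function induces an isometry of
the Picard lattice fixing $K$. It is determined by the latter up to a twist
by a line bundle.
\end{enumerate}
By (2) we may assume that $F_\bullet$ is of the first type, with $k\ge 10$.

Let $\Gamma$ be the set of isometries which take the basis $[a_\bullet]$ to an
equivalent one. It is a group, since isometries commute with mutations. It
contains the permutations of the $e_j$. By (2), applied to the span of
$[a_0],\dots,[a_5]$, it contains the twists by $\O(h)$ and $\O(e_1)$, and the
reflection in $h-e_1-e_2-e_3$; all three fix $[a_6],\dots,[a_{k+2}]$. So
$\Gamma$ contains all twists by line bundles. It also contains the Weyl group
$\We_k$, which is generated by this reflection and the permutations, and which
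we let act fixing $[\O]$.

By (1) we may assume that $[b_i]=\phi[a_i]$, where $\phi$ preserves the rank.
Let $\gamma$ be the induced isometry of the Picard lattice. By (3) it suffices
to show that $\gamma\in\We_k$.

The spherical object $\rho b_{2+j}$ has rank zero and degree one, so it is a
skyscraper sheaf up to an even shift. Moreover $c_1(b_{2+j})=\gamma(e_j)$. For
$w\in\We_k$, the classes $w^{-1}[a_i]$ are realized by a full exceptional
collection. Up to even shifts, its image under $\rho$ is again a standard
collection. By Lemma \ref{l:dir}$(b)$ we may apply Lemma \ref{l:pos} to this
presentation of $\D$, and we obtain:
\begin{itemize}
\item[$(*)$] for all $j$ and all $w\in\We_k$, the class $w\gamma(e_j)$ is one
of the $e_i$, or has all its multiplicities $m_i\ge0$.
\end{itemize}
This property is preserved when $\gamma$ is multiplied on the left by an
element of $\We_k$.

We finish with Noether's classical inequality. Suppose that $\gamma$ fixes
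$e_{l+1},\dots,e_k$, where $3\le l\le k$. Then $e=\gamma(e_l)$ lies in the
span of $h,e_1,\dots,e_l$. We claim that $e\in\We_l\,e_l$. If not, every
element $dh-\sum m_ie_i$ of the orbit $\We_l\,e$ has $m_i\ge0$ and
$3d=1+\sum m_i>0$. Choose one with $d$ minimal and $m_1\ge m_2\ge\cdots$.
Minimality gives $d\ge m_1+m_2+m_3$, and then
\begin{align*}
-1=e^2&\ge d^2-m_1^2-m_2^2-m_3(3d-1-m_1-m_2)\\
&=d(d-3m_3)-m_1(m_1-m_3)-m_2(m_2-m_3)+m_3\ \ge\ 0,
\end{align*}
a contradiction. By descending induction we may thus assume that $\gamma$
fixes $e_3,\dots,e_k$. In the span of $h,e_1,e_2$, the only classes with
$e^2=K\cdot e=-1$ are $e_1$, $e_2$ and $h-e_1-e_2$, and only the first two are
orthogonal. So $\gamma$ is the identity or a transposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:coll}]
By Proposition \ref{p:num} we may assume that $[b_i]=[a_i]$. The spherical
objects $\rho b_i$ and $F_i$ then have the same class in $K_0(E)$, so they
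are isomorphic after even shifts. Lemma \ref{l:dir}$(b)$ gives an
autoequivalence of $\D$ which takes $b_i$ to $a_i$.
\end{proof}

\section{The mirror Landau-Ginzburg models}\label{s:models}

\subsection{Vanishing cycles and periods}

Let $W:M\to\C$ be an elliptic model with reference fiber $\Sigma$, and put
$\tau=[B+i\omega]\cdot[\Sigma]$. An ordered system of arcs from the base point
to the critical values determines thimbles $\Delta_0,\dots,\Delta_r$, which
we orient, and vanishing cycles $L_i=\partial\Delta_i$. The classes
$v_i=[L_i]$ are primitive, since the $L_i$ admit gradings and so are not
contractible. The thimbles form a basis of $H_2(M,\Sigma)$. By the
Picard-Lefschetz formula, changing the arcs and the orientations realizes all
mutations and sign changes of this basis.

Let $N=\{n\in\Z^{r+1}:\sum n_iv_i=0\}$, so that $N=H_2(M)/\Z[\Sigma]$. The
class $[B+i\omega]$ induces a homomorphism
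$$\wp:N\lto\C/\Lambda_\tau,$$
which we call the {\it period} of $W$. An {\it isomorphism} of elliptic models
is a diffeomorphism of the total spaces covering a diffeomorphism of $\C$,
both preserving orientations, which matches the classes $[\omega]$, and
matches the classes $[B]$ modulo integral classes.

\begin{lemma}\label{l:models}
Given primitive classes $v_0,\dots,v_r\in\Z^2$, a point $\tau$ of the upper
half-plane, and a homomorphism $\wp:N\to\C/\Lambda_\tau$, there is an elliptic
model with these invariants. It is unique up to isomorphism.
\end{lemma}

\begin{proof}
A Lefschetz fibration over $\C$ with prescribed ordered vanishing cycles
exists and is unique up to isomorphism \cite[\S 8.2]{GS}. Every real class
which is positive on the fiber contains a compatible symplectic form, by the
argument of Thurston and Gompf; see \cite[Theorem 10.2.18]{GS} and
\cite[Proposition 5.3]{AKO}. This gives existence.

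Two classes with the same $\tau$ and $\wp$ differ by $\ell_1+\tau\ell_2$, with
$\ell_1,\ell_2\in\Hom(N,\Z)$. The term $\ell_1$ is integral. To remove the
other term, take a strip in $\C$ which crosses the $i$-th arc and separates
the $i$-th critical value from the others and from the base point. Let a
diffeomorphism of $M$ act across this strip by a loop of translations of the
fiber, of class $u$ with $u\cdot v_i=1$, and by the identity elsewhere. It
adds $\pm n_i[\Sigma]$ to each class lying over $n\in N$. Since $N$ is a
direct summand of $\Z^{r+1}$, the coordinates $n_i$ generate $\Hom(N,\Z)$. So
a product of such diffeomorphisms and their inverses removes $\tau\ell_2$.
\end{proof}

\subsection{The models $W_{X,E}$}\label{ss:WXE}

For spherical objects $F_0,\dots,F_r$ on $E$, put $v_i=(\rk F_i,\deg F_i)$.
We define the {\it period} of $F_\bullet$ to be the homomorphism
$$N\lto\Pic^0(E),\qquad n\mapsto\textstyle\bigotimes_i(\det F_i)^{n_i}.$$
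Given a standard collection and a uniformization, Lemma \ref{l:models}
produces a model with the same classes and the same period. This is the model
$W_{X,E}$ of Construction \ref{constr}.

For the first type, the period takes the value $-q$ on
$\Delta_0-2\Delta_1+\Delta_2$, and the value $p_i-p_j$ on
$\Delta_{2+i}-\Delta_{2+j}$. One mutation turns the first three classes into
$(1,0),(2,3),(1,3)$. So for $k\le9$ the underlying fibration is the fibration
$W_k$ of \cite{AKO}, by \cite[Lemma 3.1]{AKO}.

\section{Categories of vanishing cycles}\label{s:lagvc}

\subsection{Definition}

We use the conventions of \cite[\S 4.1]{AKO}. A {\it brane} in the fiber
$\Sigma$ is an embedded closed curve with a grading, the non-trivial spin
structure, and a line bundle with connection. An ordered collection of branes
in general position spans a directed $A_\infty$-category, whose operations
count immersed polygons. For the vanishing cycles this category is $\FS(W)$.

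In an elliptic model the grading of $\Sigma$ is translation-invariant, and
$L_i$ has holonomy $\exp(-2\pi i\int_{\Delta_i}B)$. A polygon $u$ is weighted
by a sign, by its boundary holonomy, and by
$\exp(2\pi i\int u^*(B+i\omega))$. The sums converge: a polygon is determined
by its corners and the signed lengths of its sides, and its area is bounded
below by a multiple of its perimeter.

In an exact model the sums are finite. A lift of the twisting class to
$H^2(M,\Sigma;\C^*)=(\C^*)^{r+1}$ prescribes the holonomies of the $L_i$. Two
lifts differ by the restriction of a local system on $\Sigma$.

\subsection{Elliptic models}\label{ss:elliptic}

Let $E_\tau=\C/\Lambda_\tau$. Every brane in $\Sigma$ is Hamiltonian isotopic
to a geodesic one. Polishchuk and Zaslow \cite{PZ} construct a bijection
$L\mapsto F(L)$ from geodesic branes to spherical objects of
$\db{\coh(E_\tau)}$, with the following properties.
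\begin{itemize}
\item It commutes with shifts, and $[L]=(\rk F(L),\deg F(L))$ in a suitable
basis of $H_1(\Sigma)$. We may prescribe this basis, subject to its
orientation.
\item For non-parallel branes there are isomorphisms
$HF^*(L,L')\cong\Hom^*(F(L),F(L'))$, compatible with $m_2$.
\item A brane of class $(0,1)$ goes to the skyscraper sheaf whose complex
coordinate is given by the position and the holonomy of the brane.
\item The construction extends to unipotent local systems. Tensoring $L$ with
the non-trivial one of rank two gives the non-split self-extension of $F(L)$.
\end{itemize}
Higher products are treated in \cite{Po,AbS,LPe}. We need complex coefficients
and must allow isotopic vanishing cycles, so we deduce the required statement
from the properties above.

\begin{prop}\label{p:PZ}
For an elliptic model, $\db{\FS(W)}\cong\D(F(L_0),\dots,F(L_r))$.
\end{prop}

\begin{proof}
Fix a very ample line bundle $\O(1)$ on $E_\tau$. For all large $m$, choose
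branes $V_m$ in general position with $F(V_m)=\O(-m)$, and place them before
the $L_i$ in order of decreasing $m$. They span an ordinary category $\cV$,
whose modules are truncated graded modules over the homogeneous coordinate
ring of $E_\tau$. Compose the Yoneda functor $L\mapsto CF^*(V_\bullet,L)$ with
sheafification. This gives an $A_\infty$-functor $\Psi$ from $\FS(W)$ to
complexes of sheaves, and it extends to any further branes placed after the
$L_i$. The module $HF^*(V_\bullet,L)$ lies in a single degree and equals
$\bigoplus_m\Hom^*(\O(-m),F(L))$. So $\Psi(L)\cong F(L)$.

We must show that $\Psi$ is bijective on $HF^*(L,L')$ when $L$ precedes $L'$.
After shifting, $F(L)$ and $F(L')$ are sheaves. The two sides have the same
dimension in each degree. They vanish if $L$ and $L'$ are parallel but not
isomorphic. If the branes are not parallel and the morphisms have degree zero,
then $\Psi$ is the isomorphism of \cite{PZ}, by compatibility with $m_2$.

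Suppose that $L$ and $L'$ are isomorphic. The continuation element in
$HF^0(L,L')$ acts invertibly on $HF^*(V_\bullet,L)$, so $\Psi$ is bijective in
degree zero. Let $L'_2$ be $L'$ tensored with the unipotent local system of
rank two. The sequence $0\to L'\to L_2'\to L'\to0$ induces short exact
sequences of Floer complexes and of $\cV$-modules. Hence $\Psi$ intertwines
the connecting maps
$$HF^0(L,L')\to HF^1(L,L'),\qquad \Hom(F(L),F(L'))\to\Ext^1(F(L),F(L')).$$
The second map is non-zero because the extension does not split. So $\Psi$ is
bijective on the line $HF^1(L,L')$.

Finally, suppose that the branes are not parallel and the morphisms have
degree one. Add a Hamiltonian copy $L''$ of $L$ at the end of the collection.
By Poincar\'e duality, the product
$HF^0(L',L'')\otimes HF^1(L,L')\to HF^1(L,L'')$ is a perfect pairing. Since
$\Psi$ is injective on its target, it is injective on $HF^1(L,L')$.
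\end{proof}

\begin{prop}\label{p:period}
There is an isomorphism of elliptic curves
$\iota:\C/\Lambda_\tau\to\Pic^0(E_\tau)$ which takes the period of $W$ to the
period of the collection $F(L_\bullet)$.
\end{prop}

\begin{proof}
Let $\cG$ be the group of pairs $(c,u)$, with $c$ a $1$-cycle in $\Sigma$ and
$u\in\C/\Z$, modulo the pairs $(\partial C,\int_C(B+i\omega))$. It is an
extension of $H_1(\Sigma)$ by $\C/\Lambda_\tau$. A brane $L$ with holonomy
$e^{-2\pi iu}$ has a class $\langle L\rangle=(L,u)\in\cG$, which is invariant
under Hamiltonian isotopy. As the thimbles are Lagrangian,
$\wp(n)=\sum n_i\langle L_i\rangle$ for $n\in N$.

Each element $x\in\cG$ over a primitive homology class is the class of a
geodesic brane $L$, unique up to an even shift. Put
$\varphi(x)=[F(L)]\in K_0(E_\tau)$, so that $\varphi(-x)=-\varphi(x)$. We
claim that
\begin{equation}\label{eq:add}
\varphi(x+x')=\varphi(x)+\varphi(x')
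\end{equation}
whenever $x$ and $x'$ lie over a basis of $H_1(\Sigma)$.

Let $L,L'$ represent $x,x'$, ordered so that $\chi(L,L')=1$. Let $L''$ be any
geodesic brane homologous to $L+L'$. For suitable gradings we have a product
of one-dimensional spaces
$$HF^0(L'',L')\otimes HF^0(L,L'')\lto HF^0(L,L').$$
By the triangle count of \cite[\S 4.4]{AKO}, it is a non-zero multiple of
$$\sum_{n\in\Z}(-1)^n\exp\bigl(\pi i\,n(n-1)\tau+2\pi i\,nz\bigr),\qquad
z\equiv\pm(x+x'-\langle L''\rangle)\pmod{\Lambda_\tau}.$$
This theta series vanishes exactly when $z\in\Lambda_\tau$. On the other side,
an autoequivalence takes $F(L),F(L''),F(L')$ to $\O,\O(p),\O_{p'}$. The
product vanishes exactly when $p=p'$, that is, when
$[F(L'')]=[F(L)]+[F(L')]$. This proves (\ref{eq:add}).

For $u\in\C/\Lambda_\tau$, equation (\ref{eq:add}) gives
$\varphi(x+u)-\varphi(x)=\varphi(x'+u)-\varphi(x')$. Any two primitive vectors
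are joined by a chain of bases, so this difference $\iota(u)$ is independent
of $x$. Taking $x$ over $(0,1)$ shows that $\iota$ is an isomorphism of
elliptic curves. By (\ref{eq:add}) and the Euclidean algorithm, $\varphi$
extends to a homomorphism $\cG\to K_0(E_\tau)$ which restricts to $\iota$.
Apply it to $\sum n_i\langle L_i\rangle$.
\end{proof}

\subsection{Exact models}\label{ss:exact}

If $\Sigma$ has boundary, let $\Fuk(\Sigma)$ be the split-closed derived
Fukaya category of closed exact graded curves with local systems. It is
Calabi-Yau of dimension one, and $\db{\FS(W)}=\D(L_0,\dots,L_r)$. Every
ordered collection of exact branes comes from an exact model, and mutations
are realized by changing the arcs \cite{SeBook,Se2}. We use two known results.

The first is due to Haiden, Katzarkov and Kontsevich
\cite[Theorem 4.3]{HKK}; see also \cite{AuS}. The indecomposable objects of
$\Fuk(\Sigma)$ are classified by homotopy classes of graded immersed primitive
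closed curves with indecomposable local systems. The spherical ones are the
embedded curves with local systems of rank one. For two non-isotopic curves of
this kind, $\dim\Hom^*$ is the geometric intersection number.

The second is due to Lekili, Perutz and Polishchuk \cite{LPe,LP}. Let $D$ be a
cycle with $n$ components. Let $\Sigma_n$ be the torus with $n$ holes, viewed
as a neighborhood of a longitude and $n$ disjoint meridians, with the grading
induced from the closed torus. Then $\Perf(D)\cong\Fuk(\Sigma_n)$. The sheaf
$\O_D$ goes to the longitude, and the skyscraper sheaves at smooth points go
to the meridians with their local systems.

Now let $D$ be an anticanonical cycle on a rational surface $X$. Fix a full
exceptional collection of line bundles on $X$; one always exists
\cite[\S 2.3]{HK}. Their restrictions to $D$ are spherical, so they correspond
to branes in $\Sigma_n$. We let $W_{X,D}$ be the model with these vanishing
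cycles. It is a mirror of $X$ by Lemma \ref{l:dir}$(b)$. For the distinguished
complex structure it is the model of \cite{HK}.

\subsection{Families of objects}\label{ss:fam}

For an elliptic model, put $\cC=\db{\coh(E_\tau)}$ and $G=E_\tau$. For an
exact model, put $\cC=\Fuk(\Sigma)$ and $G=\C^*$. In both cases
$\db{\FS(W)}$ is a category of the form considered in \S\ref{ss:directed}.
Moreover:
\begin{itemize}
\item[(F)] There are countably many algebraic families
$(F^\alpha_t)_{t\in G}$ of indecomposable objects of $\cC$, in which every
indecomposable object occurs exactly once.
\end{itemize}
On $E_\tau$ these are the images of the families $\O/\mathfrak{m}_t^l$ under
suitable autoequivalences \cite{At}. In $\Fuk(\Sigma)$ we fix the graded curve
and the size of a Jordan block, and let its eigenvalue $t$ vary. Here
``algebraic'' means that the $\A$-modules $\rho_*F_t^\alpha$ are the fibers of
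an $\A$-module with values in perfect complexes on $G$.

\section{Proof of the main theorems}\label{s:proofs}

\subsection{Existence}

\begin{proof}[Proof of Theorem \ref{th:exist}]
Let $W$ be a model with vanishing cycles (\ref{eq:classes}). For suitable
gradings, the objects $F_i'=F(L_i)$ form a standard collection on $E_\tau$. By
Proposition \ref{p:period} and Lemma \ref{l:models}, $W$ is isomorphic to the
model attached to this collection. This proves the second statement.

Now let $W=W_{X,E}$, where $(X,E)$ is given by $F_\bullet$. By Proposition
\ref{p:period}, we can identify $E$ with $E_\tau$ so that $F_\bullet$ and
$F'_\bullet$ have the same period. The homomorphism $\Z^{r+1}\to\Pic^0(E)$
given by the differences $[F_i']-[F_i]$ then vanishes on $N$. As $\Pic^0(E)$
is divisible, there are $\lambda,\mu\in\Pic^0(E)$ with
$$[F_i']-[F_i]=(\rk F_i)\,\lambda+(\deg F_i)\,\mu\qquad\text{for all }i.$$
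So translation by $\mu$, followed by tensor product with $\lambda$, takes each
$F_i$ to $F_i'$. By Proposition \ref{p:PZ},
$\db{\FS(W)}\cong\D(F'_\bullet)\cong\D(F_\bullet)=\db{\coh(X)}$.
\end{proof}

\subsection{The anticanonical divisor of a mirror}

Theorem \ref{th:converse} is contained in the following statement.

\begin{prop}\label{p:divisor}
Let $X$ be a smooth connected projective variety of dimension $n\ge2$ with a
mirror $W$, and let $\rho:\db{\coh(X)}\to\cC$ be the resulting functor. Then
$X$ is a rational surface, and there are an anticanonical divisor
$i:D\hookrightarrow X$ and a fully faithful functor $\kappa:\Perf(D)\to\cC$
with $\rho\cong\kappa\,i^*$. If $W$ is elliptic, then $D\cong E_\tau$ and
$\kappa$ is an equivalence. If $W$ is exact, then $D$ is a cycle.
\end{prop}

\begin{proof}
Since there is a full exceptional collection, the Hochschild homology of $X$
lies in degree zero. So $H^j(\O_X)=0$ for $j>0$. By \cite{To}, endofunctors
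are given by kernels on $X\times X$, and their composition by convolution,
which we denote by $*$. Let $\delta$ be the diagonal embedding. The
transformation $s$ of (\ref{eq:s}) is an element of
$\Ext^{2-n}(\delta_*\omega_X,\delta_*\O_X)$. The objects
$Q^\alpha_t=\rho_*F^\alpha_t$ are the fibers of a perfect complex $Q^\alpha$
on $X\times G$.

{\it Step 1: $s\ne0$.}
If $s=0$, then $\rho_*\rho\O_x=\O_x\oplus\O_x[n-1]$ for every $x\in X$. So
$\rho\O_x$ has an indecomposable summand $F^\alpha_t$ for which $Q^\alpha_t$
has support $\{x\}$. For each $\alpha$, the part of the support of $Q^\alpha$
which is quasi-finite over $G$ has dimension at most one. Thus $X$ is covered
by countably many curves and points, which is absurd.

Hence $s\neq0$. This forces $n=2$, and $s$ is a section of $\omega_X^{-1}$.
Its divisor $D$ is non-empty, because $H^2(\O_X)=0$. By Castelnuovo's
criterion $X$ is rational. The sequence $0\to\omega_X\to\O_X\to\O_D\to0$ gives
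$h^0(\O_D)=h^1(\O_D)=1$. In particular $J=\Pic^0(D)$ is a connected algebraic
group of dimension one.

{\it Step 2: the functor $\kappa$} (compare Seidel's noncommutative divisors
\cite{Se3}).
By (\ref{eq:s}), the monads $\rho_*\rho$ and $i_*i^*$ are two algebra
structures on the same kernel $\cK=\delta_*\O_D$, with the same unit $u$. The
powers $\cK^{*m}$ lie in non-positive degrees, so
$\Ext^{<0}(\cK^{*m},\cK)=0$. The spaces of maps $\cK^{*m}\to\cK$ are therefore
discrete, and a homotopy coherent algebra structure on $\cK$ is determined by
its unit and product in the derived category. The product is a left inverse of
$u*\id:\cK\to\cK*\cK$. The cone of this map is $\delta_*(\omega_X|_D)[1]$,
which has no non-zero map to $\cK$. So the product is unique, and the two
monads are equivalent.

Their categories of free modules are the full subcategories of $\cC$ and of
$\Perf(D)$ on the objects $\rho a$ and $i^*a$ respectively. Since the objects
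$i^*a$ split-generate $\Perf(D)$, we obtain $\kappa$. Full faithfulness gives
$\rho_*\kappa\cong i_*$.

{\it Step 3: for $\lambda\in J$, the only indecomposable $F\in\cC$ with
$\rho_*F\cong i_*\lambda$ is $\kappa\lambda$.}
As $D$ is a curve, $i^*i_*\lambda\cong\lambda\oplus\lambda\otimes\omega_X[1]$.
So the counit for $F$ is a map
$$(\epsilon,\epsilon'):\kappa\lambda\oplus\kappa(\lambda\otimes\omega_X)[1]\lto F .$$
It becomes split surjective after applying $\rho_*$, and $\rho_*\epsilon'=0$
for degree reasons. Since $\End(i_*\lambda)=\C$, the map $\rho_*\epsilon$ is an
isomorphism. So the cone $C$ of $\epsilon$ satisfies $\rho_*C=0$, and hence
$\Hom^*(\kappa\lambda,C)=0$. By duality $\Hom^*(C,\kappa\lambda)=0$. Thus
$F\cong\kappa\lambda\oplus C$, and $C=0$.

{\it Step 4: $J\cong G$ as varieties.}
Let $U_\alpha\subset G$ be the set of $t$ such that
$Q_t^\alpha\cong i_*\lambda$ for some $\lambda\in J$. We claim that $U_\alpha$
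is open, and that $t\mapsto\lambda$ is a morphism.

Let $t_0\in U_\alpha$. Each derived fiber of $Q_{t_0}^\alpha$ is zero or
$\C\oplus\C[1]$. As $X$ is proper, $t_0$ has a Zariski neighborhood $U$ over
which $Q^\alpha$ is locally the cone of an injective map $\O\to\O$. So it is a
line bundle on a Cartier divisor $Z\subset X\times U$. For $x\notin D$ we have
$\rho\O_x=0$, so $Z$ is supported on $D\times U$. The multiplicities of $Z$
can be read off at $t_0$, and therefore $Z=D\times U$. This proves the claim.

By (F) and Step 3, the maps $U_\alpha\to J$ are injective, and their images
partition $J$. An injective morphism of smooth complex curves is an open
immersion, and $J$ is irreducible. So $J$ is isomorphic to a single open subset
$U_\alpha\subset G$. Since $J$ is $\C$, $\C^*$ or an elliptic curve, it
follows that $J\cong G$.

{\it Step 5: the shape of $D$.}
We have $J=H^1(\O_D)/H^1(D,\Z)$. So $b_1(D)=2$ in the elliptic case and
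$b_1(D)=1$ in the exact case. For a divisor $0<D'<D$ we have
$H^1(\O_{D'})=H^0(K_X+D')^\vee=0$, and hence $b_1(D')=0$. It follows that $D$
is reduced.

If $D$ is irreducible, it is smooth, nodal or cuspidal, with $b_1=2,1,0$
respectively. Otherwise its components are smooth rational curves, and by
adjunction each meets the rest of $D$ with multiplicity two. Since $D$ is
connected, it is then a polygon, with $b_1=1$, or it consists of two tangent
or three concurrent curves, with $b_1=0$.

So $D$ is a cycle in the exact case. In the elliptic case $D$ is smooth and
$D\cong J\cong E_\tau$. The image of $\kappa$ is then an admissible
subcategory of the indecomposable Calabi-Yau category $\cC$, so it is all of
$\cC$.
\end{proof}

\subsection{Recovering the fiber in the noncommutative case}

\begin{prop}\label{p:rigid}
Let $\D=\D(F_\bullet)$ for a standard collection on $E$ with $q\ne0$, and let
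$\rho:\D\to\db{\coh(E)}$ be its restriction functor. Let $W$ be a mirror, and
let $\rho':\D\to\cC$ be the functor which it defines. Then $W$ is elliptic,
and $\rho'\cong\Psi\rho$ for some equivalence
$\Psi:\db{\coh(E)}\to\db{\coh(E_\tau)}$.
\end{prop}

\begin{proof}
By Lemma \ref{l:points}, $\Hom(SP_x[-2],P_x)=\Hom(P_{x+q},P_x)=0$. So the
triangle (\ref{eq:s}) for $\rho'$ splits on $P_x$. Writing $Y_x=\rho'P_x$, we
get
\begin{equation}\label{eq:split}
\rho'_*Y_x\cong P_x\oplus P_{x+q}[1].
\end{equation}
Thus $Y_x$ has an indecomposable summand $F$ such that $\rho'_*F$ is $P_x$ or
$P_x\oplus P_{x+q}[1]$. In either case $\cH^0(\rho\rho'_*F)=\O_x$. For
uncountably many $x$, these summands belong to one family $F^\alpha_t$. Over a
dense open subset of $G$, the sheaves $\cH^0(\rho\rho_*'F_t^\alpha)$ form a
flat family, necessarily of length one. This gives a non-constant rational map
from $G$ to $E$. So $G\neq\C^*$, and $W$ is elliptic.

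By (\ref{eq:split}) and (\ref{eq:PP}), the objects $Y_x$ are non-zero, and
$Y_x$ is orthogonal to $Y_y$ unless $y-x\in\{0,\pm q\}$. After composing
$\rho'$ with an autoequivalence, we may assume that some $Y_{x_0}$ has a
non-zero summand with finite support. An object orthogonal to a non-zero
object with finite support has finite support itself. Applying this twice, we
see that every $Y_x$ has finite support.

The class $c=[\rho'_*\O_z]\in K_0(\D)$ satisfies $\chi(a,c)=\rk\rho'a$, so it
does not depend on $z\in E_\tau$. It is non-zero. Indeed, otherwise the form
$\chi(\rho'a,\rho'b)$ would vanish identically, whereas by (\ref{eq:s}) it
equals $\chi(a,b)-\chi(b,a)=\chi(\rho a,\rho b)$.

The functor $\rho'_*$ takes an indecomposable summand of $Y_x$ of length $l$
to an object of class $\pm lc\ne0$. The right-hand side of (\ref{eq:split})
has class zero. So $Y_x$ has exactly two indecomposable summands, and they
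are sent to $P_x$ and $P_{x+q}[1]$. Since $\chi(a_0,P_x)=1$, both have length
one, and the spherical object $\rho'a_0$ has rank $\pm1$. Shift $\rho'$ so
that $\rho'a_0$ is a line bundle. Applying $\Hom^*(a_0,-)$ then determines the
shifts of the two summands, and we get
$$Y_x\cong\O_{f(x)}\oplus\O_{f'(x)}[1],\qquad\rho'_*\O_{f(x)}\cong P_x,$$
for some points $f(x),f'(x)\in E_\tau$.

Let $\cK$ be the kernel of $\rho'\rho_*$ on $E\times E_\tau$. Its derived
fibers over $E$ are the $Y_x$. So $\cK$ lies in non-positive degrees, and the
fibers of $\cH^0(\cK)$ are the sheaves $\O_{f(x)}$. Hence $f$ is a morphism,
and $\cH^0(\cK)$ is a line bundle on its graph. The map $f$ is injective,
because the $P_x$ are distinct, so it is an isomorphism. Therefore
$\cH^0(\cK)$ is the kernel of an equivalence $\Psi$.

The truncation $\rho'\rho_*\to\Psi$ is adjoint to a transformation
$\rho_*\to\rho'_*\Psi$. On each $\O_x$ this is a non-zero endomorphism of
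$P_x$, hence an isomorphism. Passing to left adjoints, we get a transformation
$\Psi^{-1}\rho'\to\rho$ whose cone, on any object, is orthogonal to every
$\O_x$. So it is an isomorphism.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{th:unique}, $(i)$ and $(ii)$]
In case $(ii)$, replace $E$ by the curve $D$ of Proposition \ref{p:divisor}.
In both cases $\db{\coh(X)}=\D(F_\bullet)$ for a standard collection on $E$.
By Propositions \ref{p:divisor} and \ref{p:rigid}, $W$ is elliptic, and the
functor $\rho'$ which it defines is $\Psi\rho$ for an equivalence $\Psi$.

Identify $H_2(M,\Sigma)$ with $K_0(\D(F_\bullet))$ by means of the thimbles.
The boundary map is then given by the rank and degree of $\rho'$. By
Proposition \ref{p:period}, the period of $W$ is $\iota^{-1}\det\rho'$. The
thimbles form a full exceptional collection, so by Proposition \ref{p:num} we
can change the arcs and orientations until $[\Delta_i]=[a_i]$.

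The equivalence $\Psi$ acts on ranks and degrees by an element of $SL_2(\Z)$,
and induces an isomorphism of elliptic curves
$\psi:\Pic^0(E)\to\Pic^0(E_\tau)$. So in a suitable oriented basis of
$H_1(\Sigma)$, the vanishing cycles have the classes (\ref{eq:classes}).
Moreover, the period of $W$ is the period of $F_\bullet$ followed by the
uniformization $\iota^{-1}\psi$. By Lemma \ref{l:models}, $W$ is isomorphic to
$W_{X,E}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:unique}, $(iii)$]
By Theorem \ref{th:coll}, we can change the arcs, the gradings and the
equivalence so that the thimbles correspond to the collection of line bundles
fixed in \S\ref{ss:exact}. Let $D$ and $\kappa:\Perf(D)\to\Fuk(\Sigma)$ be as
in Proposition \ref{p:divisor}. The vanishing cycles are the images under
$\kappa$ of the restrictions of these line bundles to $D$. It remains to
identify $\kappa$.

Choose a smooth point $x_j$ on each component of $D$. The spherical objects
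$\kappa\O_D$ and $\kappa\O_{x_j}$ are supported on embedded curves $\ell$ and
$m_j$. In minimal position, the $m_j$ are disjoint, and each meets $\ell$
once. Keep one $m_j$ in each isotopy class, say $n$ curves in all. A
neighborhood of their union with $\ell$ is a copy of $\Sigma_n$ in $\Sigma$.
These curves are graded and span $H_1(\Sigma_n)$, so the induced grading is
the standard one.

Suppose that a component $C$ of $\Sigma\setminus\Sigma_n$ misses
$\partial\Sigma$, and let $b$ be the number of its boundary circles. Cap off
the other holes of $\Sigma_n$ with discs. The resulting closed surface has
trivial tangent bundle, so $\chi(C)=b$, and $C$ is a disc. Then two of our
meridians are isotopic, or $n=1$ and $\Sigma$ is closed. Both are excluded. So
every complementary component meets $\partial\Sigma$, and $\Sigma$ is obtained
from $\Sigma_n$ by attaching $1$-handles. In particular, after a deformation
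of the Liouville form, $\Fuk(\Sigma_n)$ is a full subcategory of
$\Fuk(\Sigma)$.

Since $\O_D$ and the $\O_{x_j}$ split-generate $\Perf(D)$, the functor
$\kappa$ takes values in $\Fuk(\Sigma_n)\cong\Perf(D')$, where $D'$ is a cycle
with $n$ components. After a shift and a twist by a local system on $\Sigma$,
we have $\kappa\O_D=\O_{D'}$ and $\kappa\O_{x_j}=\O_{x'_j}$, where the smooth
points $x_j'$ meet every component of $D'$. A fully faithful functor commutes
with spherical twists. So $\kappa$ intertwines the tensor products with the
ample bundles $\O_D(\sum x_j)$ and $\O_{D'}(\sum x'_j)$. It therefore
identifies the two homogeneous coordinate rings, and the graded modules
attached to $\lambda$ and $\kappa\lambda$ for every line bundle $\lambda$.
Thus $D\cong D'$, and on line bundles $\kappa$ is transport along this
isomorphism. The vanishing cycles of $W$ are therefore those of $W_{X,D}$.
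\end{proof}

\begin{remark}
Taking $\Psi=\id$ in the proof of $(i)$ and $(ii)$ shows that $W_{X,E}$ does
not depend on the way in which $X$ is presented as a blowup. So the mirror is
determined by the pair $(X,E)$ and the uniformization. Uniformizations which
give different values of $e^{2\pi i\tau}$ yield non-isomorphic models, so this
last choice cannot be removed from Theorem \ref{th:unique}.
\end{remark}

\end{document}
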